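\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\on}{\operatorname}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Bir}{\on{Bir}}
\newcommand{\p}{\partial}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}

\begin{document}

\title[Euler-like vector fields and rationality]{Euler-like vector fields, additive group actions,\\ and rationality}
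\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the field of invariants of any algebraic action of the additive group on affine space, over a field of characteristic zero, is purely transcendental. Equivalently, every nontrivial such action is conjugate to a translation in the Cremona group. This solves Bass's rational triangulation problem for the additive group, where the answer was known up to dimension four. More generally, all nontrivial additive group actions on a given affine variety have birationally equivalent quotients. The proof attaches a weighting to the action, and compares the two Bia{\l}ynicki-Birula decompositions of an associated $\Gm$-variety. The same method gives a birational normal form for vector fields with zeros on projective manifolds, which contains Carrell's rationality conjecture as the case of isolated zeros.
\end{abstract}

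\maketitle

\section{Introduction}
A vector field is weighted Euler-like along a submanifold if, to leading order, its flow scales the normal directions with positive weights. Extending \cite{BLM}, Meinrenken \cite{Mei} showed that such a vector field identifies a neighborhood of the submanifold with a neighborhood of the zero section in a weighted normal bundle, and does so functorially. This gives a method for proving normal form theorems: choose a weighting adapted to the given structure, and look for an Euler-like vector field that makes the structure homogeneous. In this article we find \emph{birational} normal forms for vector fields of the opposite kind, whose linear parts are nilpotent.

Let $k$ be a field of characteristic zero. An action of the additive group $\Ga$ on affine space $\A^n$ is the flow of a locally nilpotent derivation $D$ of $k[x_1,\ldots,x_n]$. Bass \cite{Bass} found an action on $\A^3$ that is not triangular in any polynomial coordinates, and asked whether unipotent group actions on $\A^n$ become triangular in suitable \emph{rational} coordinates. For $\Ga$, this is equivalent to asking whether the field of invariants is purely transcendental over $k$ \cite{DF1}. Deveney and Finston \cite{DF2} proved this for $n\le 4$ and $k=\C$. To our knowledge, the problem has remained open for all $n\ge 5$. The field of invariants becomes purely transcendental after adjoining one variable, so no stable birational invariant can decide the question.

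We show that the answer is positive in all dimensions (Theorem \ref{th:bass}): \emph{for every locally nilpotent derivation $D\neq 0$ there are rational coordinates $y_1,\ldots,y_n$ in which}
\[ D=\frac{\p}{\p y_n}.\]
This is a special case of a result on arbitrary irreducible affine varieties $U$. The part at infinity of $U$ determines a \emph{boundary class} $\p U$, a formal sum of birational types of dimension $\dim U-1$. We prove that for every nontrivial $\Ga$-action on $U$,
\begin{equation}\label{eq:intro} \p U=\{U/\Ga\},\end{equation}
the birational type of the quotient (Theorem \ref{th:affine}). The left hand side does not depend on the action. To prove \eqref{eq:intro}, we filter the functions on $U$ in such a way that $D$ has weight one. The spectrum of the Rees algebra of this filtration carries an Euler vector field $\E$, and a lift $\delta$ of $D$ with $[\E,\delta]=\delta$, whose zeros are exactly those of $\E$. After resolving singularities, we count the orbits of $\E$ in two ways, using the tubular neighborhoods defined by $\E$ and by $-\E$.

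For smooth projective varieties, the role of the boundary is played by the fixed point set. As an application, we show that a complex projective manifold with a vector field whose zero set $Z$ is non-empty is birational to a product $Y\times \C^l$ with $\dim Y\le\dim Z$, in such a way that the vector field becomes an affine-linear vector field on $\C^l$ (Theorem \ref{th:carrell}). For finite $Z$, this includes Carrell's conjecture that the manifold is rational. Earlier work on that conjecture is discussed in Section \ref{subsec:carrell}.

Two of our tools are known. The first, an algebraic analogue of the tubular neighborhood theorem for Euler-like vector fields, is Bia{\l}ynicki-Birula's theorem \cite{BB}. The boundary class comes from the work of Larsen--Lunts, Bittner, Kontsevich--Tschinkel and Nicaise--Ottem; see Remark \ref{rem:credit}. We include proofs of both, since they are short and since the same argument is needed for \eqref{eq:intro}.

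\bigskip
{\bf Notation.} A \emph{variety} is a reduced quasi-projective scheme over $k$, not necessarily irreducible. Subvarieties are locally closed, and are described by their geometric points. We use the following two standard results.
\begin{enumerate}
\item[(R)] Every irreducible variety $S$ admits a projective birational morphism from a smooth irreducible variety, which is an isomorphism over the smooth locus of $S$, and to which every algebraic group action on $S$ lifts \cite[Theorem 3.36 and 3.9.1]{Kol}.
\item[(S)] A smooth variety with an action of a connected linear algebraic group embeds equivariantly into the projective space of a finite-dimensional representation \cite{Sum,Bri}.
\end{enumerate}
We write $\Z[\Bir_m]$ for the free abelian group on the birational equivalence classes, over $k$, of irreducible varieties of dimension $m$. If $S$ is irreducible of dimension at most $m$, then
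\[ \{S\}_m\in \Z[\Bir_m]\]
denotes the class of $S\times \A^{m-\dim S}$. For a disjoint union of irreducible varieties, we take the sum over the components.

\section{Euler-like vector fields on algebraic varieties}
\subsection{Tubular neighborhoods}
Let $W$ be a smooth variety with an action of the multiplicative group $\Gm$, generated by a vector field $\E$. A function $g$ has \emph{weight} $j$ if $g(\lambda x)=\lambda^jg(x)$, that is, $\E g=jg$. The fixed point scheme is smooth. The conormal bundle of each of its components $F$ is a sum of weight bundles with non-zero weights, which we call the \emph{weights of $F$}. Put
\[ W_F^+=\{x\in W|\ \lim_{\lambda\to 0}\lambda x\in F\},\qquad W_F^-=\{x\in W|\ \lim_{\lambda\to \infty}\lambda x\in F\}.\]
The next result shows that $\E$ is weighted Euler-like for the pair $(W_F^+,F)$, and identifies $W_F^+$ with a graded bundle over $F$. It is the algebraic counterpart of the weighted tubular neighborhood theorem of \cite[Section 5.4]{Mei}; see \cite{LM} for weightings of arbitrary order.

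\begin{proposition}[Bia{\l}ynicki-Birula \cite{BB}]\label{prop:tub}
Let $w_1,\ldots,w_r$ be the positive weights of $F$, with multiplicities. Then $W_F^+$ is a subvariety of $W$, and the limit defines a morphism $\pi\colon W_F^+\to F$. Every point of $F$ has an open neighborhood $F'\subset F$ with an isomorphism
\[ \pi^{-1}(F')\cong F'\times \A^r\]
over $F'$, in which $\E=\sum_i w_iy_i\frac{\p}{\p y_i}$. The same holds for $W_F^-$ and the negative weights.
\end{proposition}
\begin{proof}
Embed $W$ into $\PP(V)$ by (S), where $\lambda$ acts on $V=\bigoplus V_j$ by $\lambda^j$ on $V_j$. Then $F\subset\PP(V_j)$ for some $j$. The points whose limit for $\lambda\to 0$ lies in $\PP(V_j)$ form the subvariety $\PP(V_{\ge j})\setminus \PP(V_{>j})$, on which the limit is a linear projection. This proves the first assertion.

The ideal of $\overline W\setminus W$ is spanned by weight vectors, so a given point of $F$ has an invariant affine neighborhood $\Spec C\subset W$. Its fixed point scheme is defined by the ideal $I$ generated by the elements of non-zero weight. The map $C_0\to C/I$ is onto. After inverting an element of $C_0$, we may therefore assume that $F'=\Spec C/I$ is contained in $F$, and that $I/I^2$ has a basis represented by elements $y_1,\ldots,y_r$ of weights $w_1,\ldots,w_r$ and elements $z_1,\ldots,z_l$ of negative weights.

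An orbit with a limit in $\Spec C$ is contained in $\Spec C$. Hence $\pi^{-1}(F')$ is the zero set of the ideal $J$ generated by the elements of negative weight. The algebra $C/J$ is non-negatively graded, with $\OO(F')$ in weight zero. By induction on the weight, it is generated over $\OO(F')$ by the $y_i$. To see that there are no relations, note that $\on{gr}_I C=\OO(F')[y,z]$ by smoothness, and that all elements of negative weight in this ring lie in $(z)$. Consequently $(z)\subset J\subset (z)+I^N$ for all $N$, and
\[\on{gr}_I(C/J)=\on{gr}_I(C/(z))=\OO(F')[y].\]
Thus $C/J=\OO(F')[y]$. For $W_F^-$, invert the action.
\end{proof}

Suppose $W$ is irreducible. We call $F$ a \emph{source} if it has no negative weights, and a \emph{sink} if it has no positive weights. By counting dimensions, $F$ is a source if and only if $W_F^+$ is open and dense. Since the sets $W_F^+$ are disjoint, there is at most one source, and similarly at most one sink.

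\begin{remark}\label{rem:functorial}
The construction is functorial. If a connected group acts on $W$ and commutes with $\Gm$, then it preserves $F$ and $W_F^+$, and $\pi$ is equivariant. Note also that on $\pi^{-1}(Q)=Q\times \A^r$, for an irreducible affine subvariety $Q\subset F'$, any homogeneous lifts of a homogeneous basis of $(y)/(y)^2$ are again fiber coordinates: they generate the algebra, and there are $r$ of them. In particular, if a split torus commutes with $\Gm$ and fixes $F$ pointwise, then after shrinking $Q$ we may take the $y_i$ to be eigenfunctions for this torus.
\end{remark}

\subsection{Generic normal forms}
Away from the fixed points, we will use the following cases of Rosenlicht's cross-section theorem. The semi-direct product $\Ga\rtimes\Gm$ is the affine group of the line. Its actions on an affine variety correspond to a grading of the algebra of functions together with a locally nilpotent derivation of weight one.

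\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item[(a)] A $\Gm$-variety without fixed points is a finite disjoint union of invariant subvarieties of the form $Q\times\Gm$, with action $\lambda(x,z)=(x,\lambda^ez)$ for some $e\neq 0$.
\item[(b)] Let $G=\Ga$ or $G=\Ga\rtimes \Gm$, and let $S$ be an irreducible $G$-variety on which $\Ga$ acts nontrivially. Then $S$ has a $G$-invariant dense open subset of the form $Q\times\A^1$, with $Q$ smooth, where $\Ga$ acts by translation on $\A^1$. In the second case, $\Gm$ acts by the product of an action on $Q$ and a linear action on $\A^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) put $G=\Gm$; by Noetherian induction it suffices to find one non-empty open subset of the stated form. In both parts, we may thus assume that the variety $S$ is smooth and irreducible, and embed it by (S). The forms of a given large degree on $\overline S$ vanishing on $\overline S\setminus S$ are a non-zero representation of $G$. It contains an eigenvector, whose non-vanishing locus is an invariant affine open subset $\Spec C\subset S$.

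(a) Let $e>0$ generate the group spanned by the weights of $C$. After inverting a homogeneous element, $C$ contains a unit $z$ of weight $e$. Then $C=C_0[z,z^{-1}]$.

(b) Let $\delta\neq 0$ be the locally nilpotent derivation of $C$. Choose $a\in C$ with $\delta a\neq 0$ and $\delta^2a=0$, homogeneous in the second case. After inverting $\delta a$, the element $s=a/\delta a$ satisfies $\delta s=1$. Taylor's formula gives $C=(\ker\delta)[s]$, see \cite[Chapter 1]{Fre}. In the second case, $s$ is homogeneous and $\ker\delta$ is a graded subalgebra.
\end{proof}

\section{The boundary class}
\subsection{Counting orbits}\label{subsec:count}
Fix integers $0\le d\le m$.

\begin{definition}
A \emph{birational measure in dimension $\le d$} assigns to every variety $S$ of dimension $\le d$ an element $\beta(S)\in\Z[\Bir_m]$, depending only on its isomorphism class, such that
\begin{enumerate}
\item[(i)] $\beta(S)=\beta(T)+\beta(S\setminus T)$ for every closed subvariety $T\subset S$,
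\item[(ii)] $\beta(X)=\{X\}_m$ if $X$ is smooth and projective.
\end{enumerate}
\end{definition}

We will construct $\beta$ by induction on $d$. For now, suppose that it exists in dimension $\le d$. By (i), it is additive over finite partitions into subvarieties. By (R) and induction on the dimension, every $S$ is an integer combination of smooth projective varieties of dimension $\le \dim S$, modulo the relations (i) among varieties of dimension $\le\dim S$. Hence $\beta$ is unique, and
\begin{equation}\label{eq:span}
\beta(S)\in\on{span}_\Z\big\{\{Y\}_m\,\big|\ \dim Y\le \dim S\big\}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:cyl}
\beta(S\times\A^1)=0,\qquad \beta(S\times\Gm)=-\beta(S)\qquad\mbox{ if }\dim S<d.
\end{equation}
Indeed, it suffices to check the first identity for $S$ smooth and projective, where it says that $\{S\times\PP^1\}_m=\{S\}_m$. The second identity follows from the first.

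Let $M$ be a $\Gm$-variety of dimension $\le d+1$ without fixed points. Choose a partition into pieces $Q_i\times\Gm$ as in Lemma \ref{lem:generic}(a), and define the measure of the space of orbits as
\[ q(M)=\sum_i\beta(Q_i).\]
An invariant subvariety of $Q\times\Gm$ is of the form $Q'\times\Gm$, where $Q'$ is determined up to isomorphism as its quotient by $\Gm$. Passing to common refinements, we see that $q(M)$ does not depend on the partition, and that $q$ is additive over partitions into invariant subvarieties.

For example, let $\Gm$ act trivially on $Q$ and with a non-zero weight vector on the torus $\Gm^j$, where $\dim Q+j\le d+1$. After a monomial change of coordinates, only the last weight is non-zero. Hence \eqref{eq:cyl} gives
\begin{equation}\label{eq:torus} q(Q\times\Gm^j)=\beta(Q\times\Gm^{j-1})=(-1)^{j-1}\beta(Q).\end{equation}

The following lemma says that the orbits in a tubular neighborhood have the same measure as its zero section. Let $W$ be a smooth $\Gm$-variety, $p\colon W\to X$ an invariant morphism, and $T\subset X$ a closed subvariety. For $S\subset W$ we write $S_T=S\cap p^{-1}(T)$.

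\begin{lemma}\label{lem:cell}
Suppose $\dim W_T\le d+1$. If the fixed component $F$ has a positive weight, then $\dim F_T\le d$ and
\[ q\big((W_F^+\setminus F)_T\big)=\beta(F_T).\]
The same holds for $W_F^-$ if $F$ has a negative weight.
\end{lemma}
\begin{proof}
Since $p$ is invariant, $p=p\circ\pi$ on $W_F^+$. Thus $(W_F^+)_T=\pi^{-1}(F_T)$. By Proposition \ref{prop:tub}, $F_T$ has a finite partition into subvarieties $Q$ with $\pi^{-1}(Q)\cong Q\times\A^r$, where $r\ge 1$ and all weights are positive. In particular, $\dim Q\le d$. Decomposing $\A^r\setminus\{0\}$ into coordinate tori and using \eqref{eq:torus}, we find
\[ q\big(Q\times(\A^r\setminus\{0\})\big)=\sum_{j=1}^r\binom{r}{j}(-1)^{j-1}\beta(Q)=\beta(Q).\qedhere\]
\end{proof}

\subsection{Sources and sinks}
We continue to assume that $\beta$ exists in dimension $\le d$.

\begin{lemma}\label{lem:bir}
Let $\varphi\colon X'\to X$ be a birational morphism of smooth irreducible projective varieties of dimension $d+1$. Then
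\[ \beta(\varphi^{-1}(T))=\beta(T)\]
for every closed subvariety $T\neq X$.
\end{lemma}
\begin{proof}
We realize $X'$ and $X$ as the source and sink of a $\Gm$-action. The morphism $\varphi$ is the blow-up of an ideal sheaf $I$ on $X$ \cite[Theorem II.7.17]{Har}. Let $\Gm$ act on $X\times\PP^1$, with weight one on the coordinate $t$ of $\PP^1$. Let $W_1$ be the blow-up of the invariant subscheme of $X\times\{0\}$ defined by $I+(t)$. For a non-zero local section $g$ of $I$, the corresponding chart of $W_1$ has coordinate ring
\[ \OO_X[I/g][t/g].\]
This is a polynomial ring, in a variable of weight one, over the coordinate ring of a chart of $X'$. Hence these charts form a line bundle over $X'$, open in $W_1$, on which $\Gm$ acts by scalar multiplication. Also, $W_1$ contains $X\times(\PP^1\setminus\{0\})$ as an open subset. Both open subsets are smooth, and so they are unchanged by the equivariant resolution $W\to W_1$ from (R).

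We obtain a smooth irreducible projective $\Gm$-variety $W$ of dimension $d+2$, with source $X'$ and sink $X\times\{\infty\}$. The projection $p\colon W\to X$ is invariant, and restricts to $\varphi$ on the source and to the identity on the sink. We have $\dim W_T\le d+1$. Let $M$ be the set of non-fixed points in $W_T$. Since all limits exist, $M$ is the disjoint union of the sets $(W_F^+\setminus F)_T$, and also of the sets $(W_F^-\setminus F)_T$. Lemma \ref{lem:cell} gives
\[ \sum_{F\neq \mathrm{sink}}\beta(F_T)=q(M)=\sum_{F\neq\mathrm{source}}\beta(F_T).\]
After cancelling the common terms, this is the desired identity.
\end{proof}

\begin{proposition}\label{prop:beta}
For every $m$, there is a unique birational measure $\beta_m$ in dimension $\le m$, with values in $\Z[\Bir_m]$.
\end{proposition}
\begin{proof}
In dimension $\le 0$, the measure is given by (ii). Suppose $\beta$ is defined in dimension $\le d$, where $d<m$, and let $\dim S\le d+1$. Choose a smooth open subset $U\subset S$ of pure dimension $d+1$, possibly empty, with $\dim (S\setminus U)\le d$. By (R), $U$ is a dense open subset of a smooth projective variety $X$. Put
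\[ \beta(S)=\{X\}_m-\beta(X\setminus U)+\beta(S\setminus U).\]

If $X_1,X_2$ are two choices for $X$, apply (R) to the closure of the diagonal copy of $U$ in $X_1\times X_2$, one component at a time. This gives a third choice, with morphisms to $X_1$ and $X_2$ that are isomorphisms over $U$. By Lemma \ref{lem:bir}, $\beta(S)$ is therefore independent of $X$. Replacing $U$ by a dense open subset $U'$ changes both $\beta(X\setminus U)$ and $\beta(S\setminus U)$ by $\beta(U\setminus U')$. Hence $\beta(S)$ is independent of $U$ as well.

For $S$ smooth and projective, we may take $X=U$ to be the union of the components of dimension $d+1$, which proves (ii). Given a closed subvariety $T\subset S$, we may shrink $U$ so that each of its components is contained in $T$ or disjoint from $T$. Then (i) follows from additivity in dimension $\le d$.
\end{proof}

\subsection{The boundary class of a variety}
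Let $U$ be an irreducible variety of dimension $n\ge 1$, possibly singular. By (R), there is a smooth irreducible projective variety $X$, with an open subset $X^\circ$ and a proper birational morphism $X^\circ\to U$.

\begin{definition}
The \emph{boundary class} of $U$ is
\[ \p U=\beta_{n-1}(X\setminus X^\circ)\in\Z[\Bir_{n-1}].\]
\end{definition}

To see that this is well-defined, consider two choices $(X_i,X_i^\circ)$, and let $\overline U$ be a projective closure of $U$. There is a smooth projective $X$ with compatible birational morphisms to $X_1$, $X_2$ and $\overline U$. The pre-image of $X_i^\circ$ in $X$ is a dense open subset of the pre-image of $U$. Being proper over $U$, it is also closed, and so the two pre-images coincide. Now apply Lemma \ref{lem:bir}, with $d=m=n-1$, to the two morphisms $X\to X_i$.

\begin{proposition}\label{prop:boundary}
The boundary class has the following properties.
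\begin{enumerate}
\item[(a)] If $U'\to U$ is proper and birational, then $\p U'=\p U$. If $U$ is projective, then $\p U=0$.
\item[(b)] If $U$ is smooth and $U_0\subset U$ is open and dense, then
\[\p U_0=\p U+\beta_{n-1}(U\setminus U_0).\]
\item[(c)] If $Y$ is irreducible of dimension $n-1$, then $\p(Y\times\A^1)=\{Y\}_{n-1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) is immediate from the definition. For (b), use the same smooth projective closure for $U$ and $U_0$. For (c), we may assume by (a) that $Y$ is smooth, with a smooth projective closure $\overline Y$. The complement of $Y\times\A^1$ in $\overline Y\times\PP^1$ is the disjoint union of $\overline Y\times\{\infty\}$ and $(\overline Y\setminus Y)\times\A^1$. The first piece has measure $\{Y\}_{n-1}$, and the second has measure zero by \eqref{eq:cyl}.
\end{proof}

\begin{remark}\label{rem:credit}
The version of $\beta$ with values in \emph{stable} birational types is due to Larsen and Lunts \cite{LL}. Proposition \ref{prop:beta} can also be deduced from the weak factorization theorem \cite{AKMW}, by way of Bittner's presentation of the Grothendieck ring \cite{Bit} in the dimension-graded form of Nicaise and Ottem \cite{NO}; see also \cite{Bur}. If $X\setminus X^\circ$ is a simple normal crossing divisor, then $\p U$ is the alternating sum over its strata used by Kontsevich and Tschinkel \cite{KT}. The variety $W$ in Lemma \ref{lem:bir} is a birational cobordism in the sense of W{\l}odarczyk \cite{Wlo}, constructed as in \cite{AKMW}.
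\end{remark}

\section{Quotients by the additive group}
Let $U$ be an irreducible variety of dimension $n$, with a nontrivial $\Ga$-action. By Lemma \ref{lem:generic}(b), it contains an invariant open cylinder $Y\times\A^1$. The field of invariant rational functions is $k(Y)$, and we write
\[ \{U/\Ga\}=\{Y\}_{n-1}\in\Z[\Bir_{n-1}].\]
Since $\dim Y=n-1$, this class determines the field of invariants up to isomorphism over $k$.

\subsection{Smooth varieties}
For smooth varieties, the quotient is determined by the boundary together with the fixed point set $U^{\Ga}$.

\begin{theorem}\label{th:smooth}
For any nontrivial $\Ga$-action on a smooth irreducible variety $U$ of dimension $n$,
\[ \{U/\Ga\}=\p U+\beta_{n-1}(U^{\Ga}).\]
\end{theorem}
\begin{proof}
Let $U_0=Y\times\A^1$ be an invariant open cylinder. By Proposition \ref{prop:boundary},
\[ \{U/\Ga\}=\p U_0=\p U+\beta_{n-1}(U\setminus U_0).\]
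The complement of $U^{\Ga}$ in $U\setminus U_0$ is a $\Ga$-variety of dimension $\le n-1$ without fixed points. By Lemma \ref{lem:generic}(b) and Noetherian induction, it is a finite disjoint union of cylinders. Hence it has measure zero, by \eqref{eq:cyl}.
\end{proof}

For affine varieties, we will show that there is no contribution from the fixed points. We remove them by means of a weighting.

\subsection{The filtration defined by a derivation}\label{subsec:rees}
Suppose $U=\Spec A$ is affine and irreducible, and let $D\neq 0$ be the locally nilpotent derivation of $A$ generating the action. Define
\[ A_{(j)}=\on{span}_k\big\{(D^{j_1}a_1)\cdots(D^{j_l}a_l)\,\big|\ a_i\in A,\ j_i\ge 0,\ j_1+\ldots+j_l=j\big\}.\]
These ideals form a multiplicative filtration
\[ A=A_{(0)}\supset A_{(1)}\supset A_{(2)}\supset\cdots,\qquad D A_{(j)}\subset A_{(j+1)},\]
and $A_{(1)}$ defines the fixed point set. We regard the filtration as a weighting along the fixed point set, in general a singular one.

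\begin{example}
For $D=x\frac{\p}{\p y}+y\frac{\p}{\p z}$ on $\A^3$, we have $A_{(1)}=(x,y)$ and $A_{(2)}=(x,y^2)$. The coordinates $z,y,x$ have weights $0,1,2$. This is the weighting of \cite[Section 5.1]{Mei} along the $z$-axis, for the subbundle of the normal bundle spanned by $\frac{\p}{\p y}$.
\end{example}

Consider the Rees algebra with its two derivations,
\[ \RR=\bigoplus_{j\ge 0}A_{(j)}t^j\subset A[t],\qquad \E=t\frac{\p}{\p t},\qquad \delta=tD.\]
If $a_1,\ldots,a_N$ generate $A$, then by the Leibniz rule $\RR$ is generated by the elements $t^jD^ja_i$. Only finitely many of these are non-zero. Thus $\Spec\RR$ is an irreducible affine variety, of dimension $n+1$. Since $\delta$ is locally nilpotent and $[\E,\delta]=\delta$, it carries an action of $\Ga\rtimes\Gm$. The ideal $\RR_+$ of elements of positive weight defines the \emph{zero section} $U\subset \Spec\RR$.

\begin{lemma}\label{lem:zeros}
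The fixed point sets of $\Gm$ and of $\Ga$ on $\Spec\RR$ are both equal to the zero section.
\end{lemma}
\begin{proof}
For $\Gm$ this is clear. The fixed point set of $\Ga$ is defined by the ideal generated by $\delta(\RR)$. This ideal is contained in $\RR_+$. It also contains the generators of $\RR_+$, since $t^jD^ja=\delta(t^{j-1}D^{j-1}a)$ for $j\ge 1$.
\end{proof}

The next lemma will show that the orbits outside the zero section have measure zero. From now on, $q$ is defined using $\beta=\beta_{n-1}$.

\begin{lemma}\label{lem:vanish}
Let $M$ be a variety of dimension $\le n$ with an action of $\Ga\rtimes\Gm$, such that neither $\Ga$ nor $\Gm$ has a fixed point. Then $q(M)=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:generic}(b) and Noetherian induction, we may assume that $M=Q\times\A^1$, where $\Gm$ acts on $Q$ and linearly on $\A^1$. There are no fixed points in $Q$, since there are none in $Q\times\{0\}$. Write $Q$ as a disjoint union of pieces $Q_i\times\Gm$, as in Lemma \ref{lem:generic}(a). Then $M$ is the disjoint union of the $\Gm$-invariant subvarieties $Q_i\times\Gm\times\{0\}$ and $Q_i\times\Gm\times\Gm$. By \eqref{eq:torus}, these contribute $\beta(Q_i)$ and $-\beta(Q_i)$, respectively.
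\end{proof}

\subsection{Affine varieties}
We can now prove the main result.

\begin{theorem}\label{th:affine}
For any nontrivial $\Ga$-action on an irreducible affine variety $U$,
\[ \{U/\Ga\}=\p U.\]
In particular, any two nontrivial $\Ga$-actions on $U$ have isomorphic fields of invariants, and are conjugate by a birational automorphism of $U$.
\end{theorem}
\begin{proof}
We use the notation of Section \ref{subsec:rees}. Choose $a\in A$ such that $f=Da$ is non-zero and $Df=0$. The open subset $U_f=\{f\neq 0\}$ is an invariant cylinder $Y\times \A^1$, with $Y=\Spec(\ker D)_f$ and fiber coordinate $a/f$. Multiplying $a$ by a suitable non-zero element of $\ker D$, we may assume that $Y$ is smooth. As an element of $\RR$, the function $f$ is invariant under $\Ga\rtimes\Gm$. Since $tf\in\RR$, we have $\RR_f=A_f[t]$. That is, the open subset $\{f\neq 0\}$ of $\Spec\RR$ is the smooth variety $U_f\times\A^1$.

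Let
\[ \rho\colon W\to\Spec\RR\]
be a $\Ga\rtimes\Gm$-equivariant resolution as in (R). It is an isomorphism over $U_f\times\A^1$. Let $F_0$ be the component of the fixed point set of $\Gm$ containing $U_f\times\{0\}$. It is the source of $W$. The morphism $\rho\colon F_0\to U$ is proper, and is an isomorphism over $U_f$. For $S\subset W$, write $S_T=S\cap\{f=0\}$; this is the notation of Lemma \ref{lem:cell} for $p=f\colon W\to\A^1$ and $T=\{0\}$. Since $F_0$ is smooth, Proposition \ref{prop:boundary} gives
\begin{equation}\label{eq:reduce}
\{U/\Ga\}=\p U_f=\p F_0+\beta((F_0)_T)=\p U+\beta((F_0)_T).
\end{equation}
We have to show that the last term is zero.

Since $\RR$ is non-negatively graded, every point of $\Spec\RR$ has a limit for $\lambda\to 0$, while the limit for $\lambda\to\infty$ exists only for points of the zero section. Since $\rho$ is proper, it follows that
\begin{equation}\label{eq:two} W=\bigsqcup_F W_F^+,\qquad \rho^{-1}(U)=\bigsqcup_F W_F^-.\end{equation}
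In particular, no $W_F^-$ is dense. Hence there is no sink, and every $F$ has a positive weight. The components with a negative weight are exactly those other than the source $F_0$.

Let $M$ be the set of points of $W_T$ that are not fixed by $\Gm$, and let
\[ M'=W_T\setminus\rho^{-1}(U)\subset M.\]
As $\dim W_T\le n$, we may compute $q(M)$ from each of the decompositions \eqref{eq:two}, using Lemma \ref{lem:cell} with $d=n-1$. This gives
\[ \sum_F\beta(F_T)=q(M)=q(M')+\sum_{F\neq F_0}\beta(F_T),\]
and therefore $\beta((F_0)_T)=q(M')$. The subvariety $M'$ is invariant under $\Ga\rtimes\Gm$, because $f$ and the zero section are invariant. By Lemma \ref{lem:zeros} and the equivariance of $\rho$, it contains no fixed points of $\Ga$ or of $\Gm$. Hence $q(M')=0$ by Lemma \ref{lem:vanish}, and \eqref{eq:reduce} becomes $\{U/\Ga\}=\p U$.

Finally, given two nontrivial actions, we have $k(U)=K_1(s_1)=K_2(s_2)$, where the $i$-th action fixes $K_i$ and translates $s_i$. We have shown that $K_1\cong K_2$ over $k$. Extending this isomorphism by $s_1\mapsto s_2$ gives an automorphism of $k(U)$ that intertwines the actions.
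\end{proof}

\begin{remark}
The formula fails for quasi-affine varieties. For $U=\A^2\setminus\{0\}$ and $D=x\frac{\p}{\p y}$, one has $\p U=2\{\PP^1\}_1$. The fixed point set is a punctured line, and contributes $-\{\PP^1\}_1$ in Theorem \ref{th:smooth}.
\end{remark}

\begin{remark}
Extending a unipotent group by a grading action of $\Gm$ is also the starting point of the non-reductive invariant theory of B\'erczi, Doran, Hawes and Kirwan \cite{BDHK}. Ideals built from the images of the powers of $D$ are a standard tool in the theory of locally nilpotent derivations \cite{Fre}.
\end{remark}

\section{Applications}
\subsection{Bass's triangulation problem}
An action on $\A^n$ is \emph{rationally triangulable} if one can write $k(x_1,\ldots,x_n)=k(y_1,\ldots,y_n)$ in such a way that each subfield $k(y_1,\ldots,y_i)$ is preserved. For linear $\Ga$-actions, the field of invariants is purely transcendental by Miyata's theorem \cite{Miy}. For arbitrary $\Ga$-actions on $\C^n$, Deveney and Finston \cite{DF2} showed that it is ruled, and deduced that actions on $\C^4$ are rationally triangulable. See Popov \cite{Pop} for the history of the problem.

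\begin{theorem}\label{th:bass}
Let $D\neq 0$ be a locally nilpotent derivation of $k[x_1,\ldots,x_n]$. Then the fraction field of $\ker D$ is purely transcendental over $k$. There are generators $y_1,\ldots,y_n$ of the field $k(x_1,\ldots,x_n)$ such that $D=\frac{\p}{\p y_n}$. In particular, every $\Ga$-action on $\A^n$ is rationally triangulable.
\end{theorem}
\begin{proof}
Apply Theorem \ref{th:affine} to the two actions on $\A^n$ generated by $D$ and by $\frac{\p}{\p x_n}$. As seen in its proof, the field of invariants of the first action is the fraction field of $\ker D$.
\end{proof}

\begin{remark}
The algebra $\ker D$ is not assumed to be finitely generated. On the other hand, it is essential that the action is regular. By \cite{BCSS}, there is a non-rational complex variety $Y$ such that $Y\times\A^1$ is rational. Translation in the second factor is then a birational action on an affine space whose field of invariants is not purely transcendental. Popov \cite{Pop} used such varieties to obtain non-triangulable subgroups of Cremona groups. By Theorem \ref{th:bass}, these $\Ga$-actions are not conjugate to actions by polynomial automorphisms.

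Bass's question also makes sense for unipotent groups with orbits of dimension greater than one. Our argument does not settle that case.
\end{remark}

\subsection{Birational cancellation}
Danielewski's surfaces (see \cite{Fre}) show that an isomorphism $Y\times\A^1\cong Y'\times\A^1$ need not come with an isomorphism $Y\cong Y'$. By \cite{BCSS}, a birational equivalence of the cylinders does not imply that $Y$ and $Y'$ are birational. The relation between the function fields of $Y$ and $Y'$, for isomorphic cylinders, was taken up by Abhyankar, Heinzer and Eakin \cite{AHE}. For affine varieties, the following statement is a special case of Theorem \ref{th:affine}, but it only requires the existence of the boundary class.

\begin{corollary}
If $Y,Y'$ are irreducible varieties with $Y\times\A^1\cong Y'\times\A^1$, then $Y$ and $Y'$ are birational. In particular, if $Y\times\A^1\cong\A^n$ then $Y$ is rational.
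\end{corollary}
\begin{proof}
Take boundary classes, and use Proposition \ref{prop:boundary}(c).
\end{proof}

\subsection{Vector fields on projective manifolds}\label{subsec:carrell}
Let $k=\C$. Carrell conjectured that a connected projective manifold is rational if it carries a holomorphic vector field whose zero set is finite and non-empty. For generators of $\Gm$-actions this follows from \cite{BB}. Lieberman \cite{Lie} reduced the conjecture to $\Ga$-actions with a single fixed point, and Hwang \cite{Hwa} proved it in dimension at most four. A proof in all dimensions, using finite volume flows, was announced in a preprint of Hu \cite{Hu}; we have not verified that argument, and do not use it. The following result allows zero sets of any dimension, and gives a normal form for the vector field as well.

\begin{theorem}\label{th:carrell}
Let $X$ be a connected complex projective manifold, and $V$ a holomorphic vector field on $X$ with non-empty zero set $Z$. Then there is a birational map
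\[ X\dashrightarrow Y\times\C^l,\qquad \dim Y\le\dim Z,\]
taking $V$ to a vector field on the second factor of the form
\begin{equation}\label{eq:normal}
\sum_{i=1}^l c_iy_i\frac{\p}{\p y_i}\qquad\mbox{ or }\qquad \frac{\p}{\p y_1}+\sum_{i=2}^l c_iy_i\frac{\p}{\p y_i},
\end{equation}
with constants $c_i\in\C$. In particular, if $Z$ is finite then $X$ is rational.
\end{theorem}
\begin{proof}
Let $H$ be the Zariski closure of the flow of $V$ in the algebraic group $\on{Aut}^0(X)$. It is connected and commutative, and fixes $Z$ pointwise. It acts faithfully on the jets of functions of sufficiently high order at a point of $Z$, and so it is linear. Hence $V=V_s+V_u$, where $V_s$ lies in the Lie algebra of the maximal torus $H_s\subset H$, and $V_u$ generates a possibly trivial $\Ga$-action commuting with $H_s$.

By (S), there is a homomorphism $\Gm\to H_s$ having the same fixed points in $X$ as $H_s$. Since $X$ is projective, the sets $X_F^+$ cover $X$, and so there is a source $F$. By Proposition \ref{prop:tub} and Remark \ref{rem:functorial}, the dense open subset $X_F^+$ is a graded bundle $\pi\colon X_F^+\to F$, and $\pi$ is $H$-equivariant. Over a dense open subset of any irreducible subvariety of $F$, there are fiber coordinates $y_1,\ldots,y_r$ that are eigenfunctions for $H_s$. In such coordinates, $V_s=\sum_i c_iy_i\frac{\p}{\p y_i}$. We distinguish two cases.

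Suppose first that $V_u$ does not vanish identically on $F$. Let $Q\times\A^1\subset F$ be an invariant open cylinder. The flow of $V_u$ gives an $H_s$-equivariant isomorphism
\[ \pi^{-1}(Q\times\A^1)\cong\A^1\times\pi^{-1}(Q\times\{0\}).\]
After shrinking $Q$, the right hand side is $\A^1\times Q\times\A^r$. Denoting the first coordinate by $s$, we have $V=\frac{\p}{\p s}+\sum_i c_iy_i\frac{\p}{\p y_i}$. Since $F$ is smooth and projective, Theorem \ref{th:smooth} shows that
\[ \{Q\}_m=\beta_m(F^{\Ga}),\qquad m=\dim Q.\]
But $F^{\Ga}\subset Z$. By \eqref{eq:span}, $Q$ is therefore birational to $Y\times\A^{m-\dim Y}$ for some $Y$ with $\dim Y\le\dim Z$. Including the coordinates on this affine space among the $y_i$, with $c_i=0$, we obtain the second form in \eqref{eq:normal}.

Suppose next that $V_u$ vanishes on $F$. Then $F\subset Z$, and we take $Y=F$. If $V_u=0$ we are done. Otherwise, $V_u$ is a non-zero locally nilpotent derivation of $K[y_1,\ldots,y_r]$ over $K=\C(F)$, preserving the weights for $H_s$. Its action on $(y)/(y)^2$ is nilpotent. Order the $y_i$ by increasing weight for $\Gm$, and choose them so that this action is strictly triangular. The non-linear terms of $V_uy_i$ only involve coordinates of smaller weight, and hence
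\[ V_uy_i\in K[y_1,\ldots,y_{i-1}].\]
Let $j$ be the first index with $g=V_uy_j\neq 0$. Then $V_ug=0$, and $s=y_j/g$ is an $H_s$-invariant function with $V_us=1$. For $i\neq j$ put
\[ \tilde y_i=\sum_{\nu\ge 0}\frac{(-s)^\nu}{\nu!}V_u^\nu y_i.\]
This finite sum is annihilated by $V_u$, and has the same weight for $H_s$ as $y_i$. We have $\tilde y_i=y_i$ for $i<j$, and $\tilde y_i-y_i\in K(y_1,\ldots,y_{i-1})$ for $i>j$. Thus $s$ and the $\tilde y_i$ generate $\C(X)$ over $K$, and in these coordinates $V=\frac{\p}{\p s}+\sum_{i\neq j}c_i\tilde y_i\frac{\p}{\p\tilde y_i}$.
\end{proof}

\begin{remark}
For finite $Z$, it is enough to assume that $X$ is a connected compact K\"ahler manifold. Indeed, $H^{2,0}(X)=0$ by the Carrell--Lieberman theorem \cite{CL}, and so $X$ is projective by Kodaira's embedding theorem.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AHE} S.~Abhyankar, W.~Heinzer, and P.~Eakin, \emph{On the uniqueness of the coefficient ring in a polynomial ring}, J. Algebra \textbf{23} (1972), 310--342.

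\bibitem{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki, and J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem{Bass} H.~Bass, \emph{A non-triangular action of $\Ga$ on $\A^3$}, J. Pure Appl. Algebra \textbf{33} (1984), 1--5.

\bibitem{BCSS} A.~Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. (2) \textbf{121} (1985), 283--318.

\bibitem{BDHK} G.~B\'erczi, B.~Doran, T.~Hawes, and F.~Kirwan, \emph{Geometric invariant theory for graded unipotent groups and applications}, J. Topol. \textbf{11} (2018), 826--855.

\bibitem{BB} A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. (2) \textbf{98} (1973), 480--497.

\bibitem{Bit} F.~Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. \textbf{140} (2004), 1011--1032.

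\bibitem{Bri} M.~Brion, \emph{Linearization of algebraic group actions}, Handbook of group actions, Vol. IV, International Press, 2018.

\bibitem{Bur} A.~Burke, \emph{Involution on the graded Grothendieck ring of varieties and $\mathbb{D}$-singularities}, preprint, 2025.

\bibitem{BLM} H.~Bursztyn, H.~Lima, and E.~Meinrenken, \emph{Splitting theorems for Poisson and related structures}, J. Reine Angew. Math. \textbf{754} (2019), 281--312.

\bibitem{CL} J.~Carrell and D.~Lieberman, \emph{Holomorphic vector fields and Kaehler manifolds}, Invent. Math. \textbf{21} (1973), 303--309.

\bibitem{DF1} J.~Deveney and D.~Finston, \emph{Rationally triangulable automorphisms}, J. Pure Appl. Algebra \textbf{72} (1991), 1--4.

\bibitem{DF2} J.~Deveney and D.~Finston, \emph{Fields of $\Ga$ invariants are ruled}, Canad. Math. Bull. \textbf{37} (1994), 37--41.

\bibitem{Fre} G.~Freudenburg, \emph{Algebraic theory of locally nilpotent derivations}, second ed., Encyclopaedia of Mathematical Sciences, vol. 136, Springer, 2017.

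\bibitem{Har} R.~Hartshorne, \emph{Algebraic geometry}, Graduate Texts in Mathematics, vol.~52, Springer, 1977.

\bibitem{Hu} W.~Hu, \emph{Holomorphic vector fields and rationality}, preprint, 2019.

\bibitem{Hwa} J.-M. Hwang, \emph{Additive vector fields, algebraicity and rationality}, Math. Ann. \textbf{304} (1996), 757--767.

\bibitem{Kol} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Annals of Mathematics Studies, vol. 166, Princeton University Press, 2007.

\bibitem{KT} M.~Kontsevich and Yu.~Tschinkel, \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019), 415--432.

\bibitem{LL} M.~Larsen and V.~Lunts, \emph{Motivic measures and stable birational geometry}, Mosc. Math. J. \textbf{3} (2003), 85--95.

\bibitem{Lie} D.~Lieberman, \emph{Holomorphic vector fields and rationality}, Group actions and vector fields, Lecture Notes in Math., vol. 956, Springer, 1982, pp.~99--117.

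\bibitem{LM} Y.~Loizides and E.~Meinrenken, \emph{Differential geometry of weightings}, Adv. Math. \textbf{424} (2023), 109072.

\bibitem{Mei} E.~Meinrenken, \emph{Euler-like vector fields, normal forms, and isotropic embeddings}, Indag. Math. \textbf{32} (2021), 224--245.

\bibitem{Miy} T.~Miyata, \emph{Invariants of certain groups. I}, Nagoya Math. J. \textbf{41} (1971), 69--73.

\bibitem{NO} J.~Nicaise and J.~C. Ottem, \emph{A refinement of the motivic volume, and specialization of birational types}, Rationality of varieties, Progr. Math., vol. 342, Birkh\"auser, 2021.

\bibitem{Pop} V.~L. Popov, \emph{Bass' triangulability problem}, Algebraic varieties and automorphism groups, Adv. Stud. Pure Math., vol.~75, Math. Soc. Japan, 2017, pp.~425--441.

\bibitem{Sum} H.~Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. \textbf{14} (1974), 1--28.

\bibitem{Wlo} J.~W{\l}odarczyk, \emph{Birational cobordisms and factorization of birational maps}, J. Algebraic Geom. \textbf{9} (2000), 425--449.

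\end{thebibliography}

\end{document}
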